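\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\M}[1]{\mathcal{M}(#1)}
\newcommand{\sm}{\setminus}
\newcommand{\eps}{\varepsilon}
\newcommand{\fii}{\varphi}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\K}{\mathcal{K}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title[Stable cohomology of finite index subgroups]{Stable cohomology of finite index subgroups of mapping class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, in a range of degrees which tends to infinity with the genus, the mapping class group of an orientable surface has no cohomology with coefficients in a unitary representation without invariant vectors. Hence all its finite index subgroups have the same rational cohomology in a range independent of the subgroup: the Madsen--Weiss theorem holds for every finite cover of the moduli space of curves. The proof is a study of the relative position of the subspaces fixed by geometric subgroups.
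\end{abstract}
\maketitle

\section{Introduction}
Denote by $M_{g,r}^s$ a compact, connected, oriented surface of genus $g$ with $r$ boundary components and $s$ punctures; indices equal to zero are dropped. The \emph{mapping class group} $\M{M}$ consists of the isotopy classes of orientation preserving diffeomorphisms which fix the boundary and the punctures pointwise. A subsurface $U$ of $M$ defines a \emph{geometric subgroup} $G_U$, the image of $\M{U}$ in $\M{M}$.

Paris and Rolfsen \cite{PR} and Stukow \cite{St} studied geometric subgroups up to commensurability, and in \cite{Par,St} these subgroups are used to construct irreducible unitary representations. We use them to study all unitary representations, and all finite index subgroups, at once.

\begin{theorem}\label{main}
For all $k,r,s\ge0$ there is $g_0$ such that, for $g\ge g_0$ and every unitary representation $E$ of $\M{M_{g,r}^s}$ without nonzero invariant vectors,
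\[H^q(\M{M_{g,r}^s};E)=0\quad\text{for } q\le k.\]
\end{theorem}

Here $E$ may have infinite dimension, and cohomology is not reduced.

\begin{corollary}\label{mumford}
For every $k$ there is $g_0$ such that, for $g\ge g_0$ and every finite index subgroup $\Gamma$ of $\M{M_g}$, the map
\[\qq[\kappa_1,\kappa_2,\dots]\to H^*(\Gamma;\qq)\]
given by the Miller--Morita--Mumford classes is an isomorphism in degrees at most $k$.
\end{corollary}

On the way we
\begin{itemize}
\item rewrite cycles of a geometric subgroup so that their coefficients can be averaged away -- Lemmas \ref{formula} and \ref{average};
\item start an induction with the case $k=1$ -- Theorem \ref{T};
\item show that, uniformly in the representation, the projections onto the vectors fixed by two subsurfaces with a large overlap almost commute -- Theorem \ref{overlap};
\item carry out the inductive step -- Section \ref{sec:van}.
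\end{itemize}
Section \ref{sec:app} contains the applications.

For $\Gamma=\M{M_g}$, Corollary \ref{mumford} is Mumford's conjecture, proved by Madsen and Weiss \cite{MW}. It was also known for particular families of subgroups, such as the spin mapping class groups \cite{Gal} and the subgroups of level $\ell$. The latter case is due to Hain \cite{Hain} in degree one and to Putman \cite{Put1,Put2} in higher degrees. For arbitrary $\Gamma$, degree one is a conjecture of Ivanov \cite{Iv}; see \cite{EH,LL} for partial results. Theorem \ref{main} is the analogue of the higher Kazhdan property established for arithmetic groups by Bader and Sauer \cite{BS}.

Our subject is the range $k\ge2$. The case $k=1$ is property (T), and since we have no published proof to quote, we include one. The opposite statement was announced in \cite{And}, but the question is recorded as open in \cite{Now}, where property (T) is proved for certain quotients. Our bound $g_0$ is not effective, and we do not treat nonorientable surfaces.

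Several ideas are borrowed. The spectral sequence of Lemma \ref{inj} is that of homological stability \cite{Har85,Wahl}, and its use here is close to Garland's method \cite{Gar}. Ultraproducts are used as in \cite{BS}. The averaging in Section \ref{sec:band} was suggested by Ocneanu rigidity \cite{ENO} and by de Finetti's theorem. Holomorphic maps to Hilbert space were attached to K\"ahler groups without property (T) in \cite{KS,Mok}. Lemma \ref{hodge} is in the spirit of Nori's use of the Hodge index theorem \cite{Nori}.

\section{Preliminaries}
\subsection{Definitions}
A \emph{circle} is a simple closed curve, and $t_c$ is the Dehn twist about $c$. For a union $a$ of arcs and circles, $M\sm a$ is the complement of a regular neighbourhood. We write $M_\infty$ for a surface of infinite genus with one end, compact boundary and finitely many punctures. Its mapping classes have compact support.

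If $E$ is a unitary representation of $\M{M}$, let $E^U$ be the subspace fixed by $G_U$, let $P_U$ be the orthogonal projection onto $E^U$, and put $E_U=E^{M\sm U}$. On $M_\infty$ we abbreviate $P_{M_\infty}$ to $P$. The letter $C$ denotes constants which may change from line to line.

\subsection{Standard facts}
We use the change of coordinates principle \cite{FM} freely, as well as the following facts.
\begin{enumerate}
\item[(F1)] Let $\Theta\subset U$ be a finite forest which meets $\partial U$ only in leaves, with $U\sm\Theta$ connected of genus at least $2$. Then $G_U$ is generated by finitely many twists about circles which meet $\Theta$ at most once. This follows, one arc at a time, from the usual generating sets \cite{FM,LP}.
\item[(F2)] $\M{M}$ is perfect in genus at least $3$. In genus at least $5$, a basis of $H^2(\M{M};\rr)$ is formed by the class $\kappa_1$ pulled back from the closed surface and the Euler classes $e_i$ at the punctures \cite{Har83}. These classes are bounded \cite{Mor}.
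\item[(F3)] An inclusion of connected unpunctured surfaces with nonempty boundary induces an isomorphism on $H^q(\M{\cdot};\cc)$ when the genera are large in terms of $q$ \cite{Har85}. These groups have finite classifying spaces \cite{Har86}.
\end{enumerate}
The kernel of $\M{U}\to\M{M}$ is described in \cite{PR,St}. It is trivial for all connected subsurfaces whose cohomology is used in Section \ref{sec:van}.

\subsection{Limits}
Suppose that $Y_1\subset Y_2\subset\cdots$ exhaust a surface, that $Y_n\subset M_n$, and that $E_n$ is a unitary representation of $\M{M_n}$. The \emph{limit} of the $E_n$ is their Hilbert space ultraproduct along a fixed free ultrafilter. It is a representation of $\M{\bigcup Y_n}$, and bounded sequences of vectors have limits in it. If $\M{Y}$ has property (T), then $P_Y$ commutes with taking limits.

\subsection{Three lemmas on Hilbert spaces}
A sequence of group cochains is \emph{bounded} if it is bounded at each argument.

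\begin{lemma}\label{prim}
Let $G$ have property {\rm(T)} and a finite classifying space. Suppose that $H^q(G;E)=0$ for $q<k$ whenever $E^G=0$. Then in degrees at most $k$ the coboundaries with unitary coefficients form a closed subspace, and every bounded sequence of coboundaries, with varying unitary coefficients, has a bounded sequence of primitives.
\end{lemma}
\begin{proof}
By a chain homotopy equivalence we may use a finite free resolution. Trivial representations cause no difficulty. If the estimate fails for the others, there are unit cochains $u_n\perp\ker d$ of degree less than $k$ with $du_n\to0$. The limit representation has no invariant vectors, so the cocycle $\lim u_n$ is a coboundary. It is also orthogonal to all coboundaries, a contradiction.
\end{proof}

\begin{lemma}\label{commute}
Let $L,L'$ be commuting subgroups of $G$, where $L'$ has property {\rm(T)}. The restriction to $L$ of a class in $H^q(G;E)$ lies in $H^q(L;E^{L'})$. If moreover $L$ is normal, $E^{L'}=0$ and $H^q(L;E)=0$ for $q<k$, then $H^q(G;E)=0$ for $q\le k$.
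\end{lemma}
\begin{proof}
A restricted class is fixed by $L'$, so it is killed by the Laplacian of a finite generating set of $L'$. This Laplacian commutes with $L$ and is invertible on $(E^{L'})^\perp$. For the second statement, restriction to $L$ is injective in degrees at most $k$ by the Hochschild--Serre spectral sequence.
\end{proof}

\begin{lemma}\label{distr}
Let $V_1,\dots,V_l$ be closed subspaces of a Hilbert space $H$. Let $P_S$ be the projection onto $V_S=\bigcap_{i\in S}V_i$, where $V_\emptyset=H$, and suppose that $\|P_SP_{S'}-P_{S\cup S'}\|\le2^{-l-1}$ for all $S,S'$. Then there are closed subspaces $H_S$ such that $V_S=\bigoplus_{S'\supseteq S}H_{S'}$ and $\|\sum v_S\|^2\ge\frac12\sum\|v_S\|^2$ for $v_S\in H_S$.
\end{lemma}
\begin{proof}
Let $H_S$ be the orthogonal complement in $V_S$ of all $V_{S'}$ with $S'\supsetneq S$. If $S\ne S'$, then $P_{S\cup S'}$ kills $H_S$ or $H_{S'}$, so $|\ip{v_S,v_{S'}}|\le2^{-l-1}\|v_S\|\|v_{S'}\|$. This gives the inequality. In particular all sums of the $H_S$ are direct and closed, and the formula for $V_S$ follows by downward induction.
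\end{proof}

\section{Bands and averaging}\label{sec:band}
\subsection{Bands}
Fix disjoint intervals $I^\pm\subset\partial M$. A \emph{band of genus $w$} is an isotopy class of embeddings $M_{w,1}\to M$, with connected complement, which meet $\partial M$ exactly in $I^\pm$, along two fixed boundary intervals. Bands of genus zero are thickened nonseparating arcs. Two bands are \emph{adjacent} if, after narrowing their ends, they can be made disjoint with connected complement. For fixed $w$ there is one orbit of bands. There are two orbits, or \emph{types}, of unordered adjacent pairs, distinguished by comparing the orders of the ends in $I^+$ and $I^-$.

A circle $c$ \emph{crosses} disjoint bands $A_1,\dots,A_K$ \emph{once} if they run side by side through a rectangle starting at $I^+$ or $I^-$, and $c$ crosses this rectangle once and otherwise misses the bands. If $K>1$ we also require that for each $j$ some circle meets $A_j$ once and misses $c$ and the other bands.

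\begin{lemma}\label{mean}
Let $M$ have genus at least $10(w+1)K$. Let $\fii$ be an equivariant map from bands of genus $w$ to a unitary representation, and let $d$ be the larger of the two values of $\|\fii(A)-\fii(A')\|$ on adjacent pairs. If $c$ crosses $A_1,\dots,A_K$ once, then
\[\Big\|(t_c-1)\frac1K\sum_j\fii(A_j)\Big\|\le\frac{Cd}{\sqrt K},\]
where $C$ is an absolute constant.
\end{lemma}
\begin{proof}
Number the bands in their order across the rectangle. The bands $A_i$ and $t_cA_j$ cross once. For one of the two numberings and all $i<j$, this crossing can be slid off the end of the rectangle. Thus $(A_i,t_cA_j)$ is adjacent, and its type is opposite to that of $(A_i,A_j)$.

If $K=1$, run a second band beside $A_1$ on the appropriate side, with a detour through handles missed by $A_1\cup c$. It is adjacent to both $A_1$ and $t_cA_1$, which gives the bound $2d$.

Let $K>1$. For finite families $(x_i)$, $(y_j)$ with means $\bar x,\bar y$,
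\begin{equation}\label{var}
\|\bar x-\bar y\|^2=\operatorname{avg}\|x_i-y_j\|^2-\tfrac12\operatorname{avg}\|x_i-x_{i'}\|^2-\tfrac12\operatorname{avg}\|y_j-y_{j'}\|^2 .
\end{equation}
Let $d_0,d_1$ be the distances for the two types. By the genus assumption there are $K$ bands, crossed once by some circle, all of whose pairs have a prescribed type $\tau$. Apply \eqref{var} to the first half of them and the twisted second half. This gives $d_{1-\tau}^2\ge(1-3/K)d_\tau^2$, so $|d_0^2-d_1^2|\le3d^2/K$.

By \eqref{var} again, two families of at least $K/3$ bands whose union is pairwise adjacent have means within $Cd/\sqrt K$. Therefore, if $\bar x,\bar y$ are the means over the two halves of $A_1,\dots,A_K$, both $\bar y$ and $t_c\bar y$ are within $Cd/\sqrt K$ of $\bar x$. The lemma follows.
\end{proof}

\begin{lemma}\label{indep}
On $M_\infty$, let $\fii,\fii'$ be equivariant maps on bands of genus zero. If $A,A'$ are adjacent, then $\ip{\fii(A),\fii'(A')}=\ip{P\fii(A),P\fii'(A')}$.
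\end{lemma}
\begin{proof}
We may assume $P\fii=P\fii'=0$. Choose disjoint proper rays from $I^\pm$ which do not separate the members of some exhaustion. Let $A_n$ follow the first ray, pass to the second through a handle of its own far away, and return along it. We can arrange that all pairs $(A_1,A_n)$ lie in one orbit, of either prescribed type.

By (F1) the group is generated by twists about circles meeting the rays at most once. By Lemma \ref{mean}, the Ces\`aro means of $\fii(A_n)$ are asymptotically fixed by each such twist. So they tend weakly to zero. As $\ip{\fii(A_n),\fii'(A_1)}$ is constant for $n>1$, it vanishes. Exchanging $\fii$ and $\fii'$ covers the remaining ordered pairs.
\end{proof}

\begin{corollary}\label{cut}
Let $Y\subset M_\infty$ be a compact subsurface with connected complement. Let the rectangle $\beta$ be a neighbourhood of a proper arc of $Y$ with ends off $\partial M_\infty$, and let $A$ be the projection onto $E_{Y\sm\beta}$.
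\begin{enumerate}
\item If $u,u'$ are supported off $Y\sm\beta$, and $u\beta,u'\beta$ are adjacent in the complement of $Y\sm\beta$, then $\ip{u\xi,u'\xi'}=\ip{A\xi,A\xi'}$ for $\xi,\xi'\in E_Y$.
\item If $\beta\subset Y'\subset Y$, the complement of $Y'$ is connected and $\xi\in E_{Y'}$, then $A\xi$ is the projection of $\xi$ onto $E_{Y'\sm\beta}$.
\end{enumerate}
\end{corollary}
\begin{proof}
For (1), apply Lemma \ref{indep} to $u\beta\mapsto u\xi$ and $u\beta\mapsto u\xi'$. By (1), both projections in (2) are the weak limit of $u_n\xi$, for any sequence with pairwise adjacent $u_n\beta$.
\end{proof}

\begin{corollary}\label{square}
A band of genus $2m$ contains $m^2$ bands $a_{ij}$ of genus zero such that, for every equivariant $\fii$ on $M_\infty$, the vectors $(1-P)\fii(a_{ij})$ are pairwise orthogonal.
\end{corollary}
\begin{proof}
Write the band as a concatenation of two bands of genus $m$, and choose $m$ pairwise adjacent arcs through each. Let $a_{ij}$ be their concatenations. If $j\ne j'$, apply Corollary \ref{cut}(1) with $Y\sm\beta$ equal to the first half. By part (2), $A\fii(a_{ij})=P\fii(a_{ij})$, since what remains of $a_{ij}$ retracts into the boundary. The case $i\ne i'$ is symmetric.
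\end{proof}

\subsection{Moving cycles}
Let $W$ have genus at least $3$, one boundary component and at most one puncture. A system of disjoint arcs \emph{fills} $W$ if it cuts $W$ into discs with at most one puncture.

\begin{lemma}\label{arcs}
There is a contractible simplicial complex $\K$ with a free cocompact action of $\M{W}$, and an equivariant choice of a filling system $\alpha(v)$ for each vertex $v$, with the following properties. Adjacent vertices lie in different orbits, and their systems are disjoint up to isotopy fixing endpoints. Systems in different orbits have no common endpoints.
\end{lemma}
\begin{proof}
Start with the order complex of filling systems based at a point of $\partial W$. It is contractible and the action is free and cocompact \cite{Har86,Pen}. A point of it is a system of arcs with weights of sum $1$. The arcs of weight at least some fixed $c>0$ already fill.

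The ends of the arcs are linearly ordered. Allot to them consecutive intervals of $\partial W=[0,2]/(0\sim2)$ whose lengths are the weights, and widen each arc to a rectangle foliated by parallel leaves. The ends of the intervals are Lipschitz functions on the complex.

Subdivide equivariantly, with mesh $\delta$ and valence bounded independently of $\delta$. Treat the orbits of vertices in turn. At a representative $v$, choose one leaf in each rectangle of weight at least $c$. Require its endpoints to be at distance at least $\Lambda\delta$ from the ends of the intervals and from the endpoints already chosen at neighbours of $v$. Here $\Lambda$ is a large multiple of the Lipschitz constant. Only a set of measure $O(\delta)$ is excluded, so this is possible for small $\delta$.

If $v,v'$ are adjacent, the leaves chosen at $v'$ become leaves of the foliation at $v$ after their endpoints are moved by less than $\Lambda\delta$. They pass no endpoint of $\alpha(v)$, so the two systems are disjoint. A small perturbation makes all endpoints distinct.
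\end{proof}

Call the orbits of vertices \emph{colours}. Fix $\rho\ge1$ and replace each $\alpha(v)$ by $\rho$ close parallel copies. A \emph{slot} is the pair of endpoints of one of the resulting arcs. There are finitely many slots, and each has a colour.

Embed $W$ in a larger surface, and join the two points of each slot $s$ by an \emph{outer arc} $e_s$ outside $W$, these arcs being disjoint. The outer arcs close up $\alpha(v)$ to a family of circles. Let $T_v$ be the product of the twists about them. Then $T_{xv}=xT_vx^{-1}$ for $x\in G_W$, and $T_v,T_{v'}$ commute if $v,v'$ are adjacent. For a simplex $\tau$ put $T_\tau=\prod_{v\in\tau}T_v$.

\begin{lemma}\label{formula}
Let $z\in C_k(\K)\otimes_{G_W}E$ be a cycle, and let $c$ be a homogeneous $k$-cocycle on a group containing $G_W$ and all $T_v$. Then $\ip{[c|_{G_W}],z}$ is a finite sum of terms
\begin{equation}\label{term}
\pm\ip{c(x_0,T_{\sigma_1}^{-1}x_1,\dots,T_{\sigma_k}^{-1}x_k),\,T_v\xi}.
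\end{equation}
Here $x_l\in G_W$, $\xi$ is a coefficient of $z$, and no simplex $\sigma_l$ has a vertex of the colour of $v$. The data $x_l,\sigma_l,v,\xi$ and the signs do not depend on the outer arcs.
\end{lemma}
\begin{proof}
Choose an equivariant map $\tau\mapsto x_\tau$ from simplices to $G_W$. The maps $\tau\mapsto x_\tau$ and $\tau\mapsto T_\tau^{-1}x_\tau$ define $G_W$-equivariant chain maps from the barycentric subdivision of $\K$ to the homogeneous bar resolution. These are equivariantly homotopic, so we may compute with the second. On a flag $\{v\}=\tau_0\subset\dots\subset\tau_k$, translate by $T_v$ and put $\sigma_l=\tau_l\sm\{v\}$.
\end{proof}

\begin{lemma}\label{average}
Let $W\subset M_\infty$. For each slot $s$ of the colour of $v$, let $e_{s,1},\dots,e_{s,m}$ be outer arcs. Suppose that all these arcs have disjoint interiors and together do not separate $M_\infty\sm W$. Let $\overline T_v$ be the average of $T_v$ over all choices of one arc for each slot. Then, with $C$ independent of $m$,
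\[\|\overline T_v\xi-P\xi\|\le Cm^{-\rho/2}\|\xi\|\qquad\text{for }\xi\in E_W.\]
\end{lemma}
\begin{proof}
We may assume $P\xi=0$. Extend the families to infinite ones. Let $t_{s,j}$ be the twist defined by $e_{s,j}$ and the arc $\alpha_s$ of $\alpha(v)$. Let $A_s$ be a weak operator limit point of $t_{s,j}$ as $j\to\infty$, and put $R_s=\frac1m\sum_{j\le m}t_{s,j}-A_s$. Operators belonging to different slots commute.

Let $Y$ be obtained from $W$ by cutting along arcs, or adding finitely many outer arcs, of other slots. Apply Corollary \ref{cut} to a neighbourhood $\beta$ of $\alpha_s$; the bands $t_{s,j}\beta$ are pairwise adjacent. It shows that on $E_Y$ the operator $A_s$ is the projection onto $E_{Y\sm\alpha_s}$, and $R_s$ has norm at most $m^{-1/2}$.

Expand $\overline T_v\xi=\prod_s(A_s+R_s)\xi$. Suppose that a term contains $A_s$ for all slots of one of the $\rho$ filling systems. Applying these factors first projects $\xi$ onto $E_Y$, where $Y$ is a union of discs with at most one puncture. This is $P\xi=0$. Every other term has at least $\rho$ factors $R_s$.
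\end{proof}

\section{The first cohomology}\label{sec:T}
\begin{theorem}\label{T}
For all $r,s$, the group $\M{M_{g,r}^s}$ has property {\rm(T)} if $g$ is large.
\end{theorem}

We use Hodge theory to find cocycles for which the first entry of \eqref{term} grows polynomially in $m$, and then apply Lemma \ref{average} with $\rho$ large. In this section $\Gamma=\M{M_g^s}$ with $g\ge12$, and affine actions are isometric actions on complex Hilbert spaces.

\subsection{Sector areas}
\begin{lemma}\label{flux}
Let $T$ be central in a perfect group with a finite generating set $S$. For an affine action and a point $x$, let $\nu$ be the spectral measure of $Tx-x$ for the linear part $e^{i\mu}$ of $T$, where $\mu\in(-\pi,\pi]$. Then
\[\int|\mu|^{-1}d\nu\le C\max_{u\in S}\|ux-x\|^2,\]
where $C$ is independent of the action.
\end{lemma}
\begin{proof}
Put $b(u)=ux-x$, so that $(u-1)b(T)=(T-1)b(u)$. Hence the $T$-fixed part of $b(T)$ is invariant, and it vanishes by perfectness. Let $Q$ be the spectral projection for $\delta<\pm\mu\le2\delta\le1$, and let $v=Qb(T)$. Then $\|(u-1)v\|\le2\delta\|Qb(u)\|$. The function $u\mapsto\im\ip{uv,v}$ is additive up to the error $\im\ip{(u-1)(u'-1)v,v}$. Writing $T$ as a product of commutators, we get
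\[\delta\|v\|^2\le C|\im\ip{Tv,v}|\le C\delta^2\sum_{u\in S}\|Qb(u)\|^2 .\]
Divide by $\delta^2$ and sum over dyadic $\delta$.
\end{proof}

A \emph{small subsurface} is a copy $Y$ of $M_{5,2}$ whose boundary circles do not bound unpunctured discs. Fix generators of $\M{M_{5,2}}$. For an affine action of $\Gamma$, let $N$ be the maximum, over small subsurfaces $Y$, of $\inf_x\max_u\|ux-x\|$, where $u$ runs over the generators of $G_Y$. Every essential circle is a boundary circle of a small subsurface, so Lemma \ref{flux} applies to all powers $T$ of twists.

Areas are measured with the symplectic form $\im\ip{\cdot,\cdot}$, signed to be positive on complex lines. For a $T$-equivariant path $p$ with $p(0)=x$ and $p(1)=Tx$, define the \emph{sector area}
\[\Phi(p)=\tfrac14\int\cot(\mu/2)\,d\nu+\big(\text{area between $p|_{[0,1]}$ and its chord}\big).\]
If $T$ fixes a point, this is the area of the cone on $p|_{[0,1]}$ from that point. In general, decompose the space according to $\mu=0$ and the dyadic intervals of $|\mu|$. Then $T$ has a fixed point in each summand, and $\Phi$ is the sum of the corresponding areas. So the area swept by an equivariant homotopy is the change in $\Phi$.

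Suppose that $f$ is holomorphic for large $\im w$, that $f(w+1)=Tf(w)$, and that $f$ grows at most linearly in vertical strips. Then
\begin{equation}\label{pos}
\Phi\big(\theta\mapsto f(\theta+iy)\big)\ge0 .
\end{equation}
Indeed, in each summand put the origin at a fixed point. The function $\|f\|^2$ is periodic, log-subharmonic and of polynomial growth, hence bounded. So the convex function $\int_0^1\|f(\theta+iy)\|^2d\theta$ does not increase, and the sector area is $-\frac14$ times its derivative.

\subsection{Holomorphic maps}
Near a stable curve, the Deligne--Mumford orbifold has coordinates $(t_j,u)$ in which the boundary is $\prod t_j=0$ \cite{ACG}. Put $w_j=\log t_j/2\pi i$; the corresponding twist $T_j$ acts by $w_j\mapsto w_j+1$.

A holomorphic map $f$ from Teichm\"uller space to a Hilbert space, equivariant for an affine action, is \emph{tame} if the following holds. In all such coordinates at a curve with one node, $\partial f/\partial w$ is bounded as $\im w\to\infty$, locally uniformly in $u$.

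\begin{lemma}\label{hol}
If $\Gamma$ does not have property {\rm(T)}, there is a nonconstant tame map.
\end{lemma}
\begin{proof}
By Shalom's theorem \cite{Sh} there is an affine action without almost fixed points. Give moduli space a complete K\"ahler metric comparable to $\sum|dw_j|^2/(\im w_j)^2+|du|^2$ in the above charts \cite{LSY}.

We first construct a smooth equivariant map of finite energy. Let $\chi$ be a bump function. For $w=\theta+iy$, let $A_j(w)$ be the convex combination of the maps $T_j^n$ with weights proportional to $\chi((\theta-n)/y)$. In a chart take $\prod_jA_j(w_j)x$, averaged over the finite isotropy group. For bounded $\theta_j$, its distance from $x$ and the norm of its differential are at most $C\sum_j(1+\lambda_j(y_j))$, where
\[\lambda_j(y)=y^{-1}\sum_{|n|\le Cy}\|T_j^nx-x\|.\]
These functions are square integrable, because
\[\int_1^\infty\lambda_j^2\,\frac{dy}{y^2}\le C\sum_{n\ge1}\frac{\|T_j^nx-x\|^2}{n^2}\le C\int|\mu|^{-1}d\nu<\infty.\]
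A smooth partition of unity on the compactification has bounded differential, so it glues these maps to a map $f_0$ with $df_0\in L^2$.

We now use $L^2$ Hodge theory on a complete K\"ahler orbifold \cite[\S1]{Gro}, whose proofs apply unchanged to flat bundles of Hilbert spaces. It gives $df_0=h+\lim d\phi_n$, with $\phi_n$ compactly supported, $h$ harmonic, and $h^{1,0},h^{0,1}$ closed. If $h=0$, the averages of $f_0-\phi_n$ over a ball are almost fixed points. So, after conjugating the representation if necessary, $h^{1,0}\ne0$. Let $f$ be its primitive. The function $\|\partial f/\partial w\|^2$ is plurisubharmonic and Lebesgue integrable in $(w,u)$ over a period. It is bounded by the mean value inequality.
\end{proof}

Tame maps can be restricted to a connected essential subsurface $Z$. Let $\widehat Z$ be $Z$ with its boundary circles collapsed to punctures, and let $Q$ be the projection onto the vectors fixed by the linear parts of the boundary twists. By Lemma \ref{flux}, $Qf$ is invariant under these twists. It grows at most logarithmically in each corresponding $t_j$, so it extends holomorphically to the stratum where $\partial Z$ is pinched. Fixing the other components of the nodal curve gives a holomorphic map on the Teichm\"uller space of $\widehat Z$, equivariant for the projected action. Its constant $N$ is no larger than that of $f$.

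This map is tame. Let $w$ belong to a further node. While all $t_j\ne0$, the function $\|\partial Qf/\partial w\|$ is bounded, periodic and subharmonic for $\im w\ge y_0$. So it is bounded by its values on $\im w=y_0$, and this persists as $t_j\to0$.

\subsection{Polynomial bounds}
A \emph{test curve} is a punctured compact Riemann surface with a holomorphic map to the moduli orbifold, such that at each puncture the limit has exactly one node and the monodromy is a power of the corresponding twist. Suitable finite covers of general complete intersection curves are test curves.

\begin{lemma}\label{area}
Let $f$ be tame, and let $F$ be a test curve of genus $p$ with $q$ punctures and monodromy exponents at most $e$. The area of $f$ on $F$ is at most $C(s+1)(p+q)N^2$, where $C$ depends only on $g$ and $e$.
\end{lemma}
\begin{proof}
The invariant symplectic form defines a class in $H^2(\Gamma;\rr)$, which is $a\kappa_1+\sum a_ie_i$ by (F2). Each coefficient is computed on a fixed $2$-cycle of the group of a small subsurface. For $a_i$ take a subsurface with one boundary circle around the $i$-th puncture. Hence $|a|,|a_i|\le CN^2$.

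Remove small discs around the punctures of $F$. By \eqref{pos}, the remaining area does not decrease if we add the sector areas of the boundary paths. The resulting sum is invariant under equivariant homotopy.

At each puncture choose a small subsurface $Y$ bounded by the vanishing circle, and a point $x$ which the generators of $G_Y$ move by at most $N+\eps$. Deform the boundary path to the chord from $x$ to $Tx$. Its sector area is at most $C(N+\eps)^2$ in absolute value, by Lemma \ref{flux}. So is the area of a fixed surface which expresses $T$ as a product of commutators in $G_Y$, mapped piecewise affinely with vertices in the orbit of $x$.

Capping with these surfaces gives a closed surface of genus at most $p+Cq$. Since $\kappa_1$ and the $e_i$ are bounded classes, its area is at most $C(s+1)(p+q)N^2$. Let $\eps\to0$.
\end{proof}

In particular $N>0$ for a nonconstant tame map, since test curves pass through a general point in a general direction.

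\begin{lemma}\label{poly}
Fix a Riemannian metric on $M_g$ and finitely many orientation preserving diffeomorphisms. Let $\mathbf p$ consist of $n$ points fixed by them, at mutual distances at least $n^{-2}$, with $n$ large. Let $f$ be a tame map for $(M_g,\mathbf p)$ with $N\le1$. Then there is a point $x$ such that
\begin{enumerate}
\item pushing one point along a loop of length $\ell$ which stays $n^{-3}$ away from the others moves $x$ by at most $C\ell n^4$;
\item each of the given diffeomorphisms moves $x$ by at most $Cn^5$.
\end{enumerate}
The constant is independent of $n$, $\mathbf p$ and $f$.
\end{lemma}
\begin{proof}
Let $B_0$ be a general complete intersection curve in the moduli space of $M_g$. By the Lefschetz theorem, $\pi_1B_0$ maps onto $\M{M_g}$. Choose a complex structure $J$ representing a point of $B_0$, and put $x=f(J,\mathbf p)$.

For any fixed complex structure, moving one point gives a test curve, which has area at most $Cn^2$ by Lemma \ref{area}. By the mean value inequality, the derivative of $f$ in this point is at most $Cn^4$ as long as it is $n^{-3}$ away from the others. This proves (1).

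Let $u$ be one of the diffeomorphisms. For any configuration $\mathbf q$ put
\[\delta(\mathbf q)=\|f(J,\mathbf q)-f(u^*J,\mathbf q)\|,\]
using the same marking in both terms. We must bound $\delta(\mathbf p)$. Two $n^{-2}$-separated configurations are joined by $2n$ moves of single points which have bounded length and keep the separation $n^{-3}$. So it is enough to find one such configuration with $\delta(\mathbf q)\le Cn^5$.

Choose a finite cover $B$ of $B_0$ with a stable family $X\to\overline B$. Choose a path $\beta$ in $B$ which lifts to a path from $J$ to $u^*J$ in Teichm\"uller space. Let $D_t$ be a general pencil of hyperplane sections of $X$, of degree $d$ over $\overline B$. Its base points lie in distinct smooth fibres, away from $\beta$. For $t$ in a suitable small disc, $D_t$ is unramified near $\beta$, misses the nodes, and is transverse to the fibres at the base points. Choose $t_1,\dots,t_n$ in this disc at mutual distances at least $1/Cn$.

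The normalised fibre product of the $D_{t_i}$ has degree $d^n$ over $\overline B$. It is ramified over at most $Cn$ points, with indices at most $d!$. It parametrises curves with $n$ marked points. These points collide only at base points of the pencil, and there with distinct velocities, which produces a single node. So the components of the fibre product are test curves with bounded exponents, and the sum of their numbers $p+q$ is at most $Cnd^n$.

By Lemma \ref{area}, some sheet over a fixed neighbourhood of $\beta$ has area at most $Cn^2$. The image under $f$ of the corresponding lift of $\beta$ has length at most $Cn$. Trivialise $X$ smoothly along $\beta$, preserving all $D_t$ with $t$ in the disc. The lift then joins $(J,\mathbf q)$ to $(v^*J,\mathbf q)$, where $\mathbf q$ is $1/Cn$-separated and $v$ is a fixed diffeomorphism isotopic to $u$. A fixed isotopy from $v$ to $u$ amounts to moving the $n$ points with bounded speed and separation $1/Cn$. This costs at most $Cn^5$.
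\end{proof}

\begin{proof}[Proof of Theorem \ref{T}]
A perfect central extension of a group with property (T) has property (T) \cite[Theorem 1.7.11]{BHV}, so we may assume $r=0$. Suppose that the theorem fails for infinitely many $g$. Choose tame maps $f_g$ with $N=1$, and small subsurfaces $Y_g$ at which $N$ is attained. One boundary circle of $Y_g$ borders a complementary component whose genus tends to infinity. Call the other circle $\partial$, and let $W=M_{5,1}^1$ be obtained from $Y_g$ by collapsing $\partial$.

The reduced cohomology class of the action on $G_{Y_g}$ has norm bounded below. Its harmonic representative is fixed by the centraliser of $G_{Y_g}$, and in particular by $t_\partial$. So there are bounded $1$-cycles $z_g$ on the complex $\K$ of $W$ which pair to $1$ with these classes, and whose coefficients are fixed by the centraliser. Let $E$ be the limit of the subspaces fixed by $t_\partial$. It is a representation for a surface $M_\infty\supset W$, and $z=\lim z_g$ has coefficients in $E_W$.

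Take $\rho=12$. Fix outer arcs $e_s$ in a surface $Z_0\supset W$ of genus at least $12$ with one boundary component, so that they do not separate $Z_0\sm W$. Given $m$, form $Z$ by removing $m$ tiny discs evenly spaced on a short segment beside each $e_s$. Let $e_{s,j}$ be $e_s$ pushed across the first $j$ of them. Embed $Z$ in $M_\infty$, extending the inclusion of $W$, with connected complement. Then Lemma \ref{average} applies to the arcs $e_{s,j}$.

Restrict $f_g$ to $\widehat Z$, which has fixed genus and $O(m)$ punctures. In $\M{\widehat Z}$, the twists defined by $e_{s,j}$ and $e_{s,j-1}$ differ by a push of one puncture along a loop of bounded length. Apply Lemma \ref{poly} to generators of $G_W$ and to the twists defined by the $e_s$ at one vertex of each colour. Passing to the limit in $g$, we get a cocycle $c$ on the group generated by $G_W$ and all these twists. It pairs to $1$ with $z$. For every choice of the arcs $e_{s,j}$, its values in \eqref{term} have norm at most $Cm^5$, with $C$ independent of $m$.

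As $G_W$ is perfect, $c$ pairs trivially with $Pz$, so we may replace $z$ by $z-Pz$. Average the formula of Lemma \ref{formula} over all choices of outer arcs. The two entries of \eqref{term} depend on disjoint sets of slots. Hence $1\le Cm^5m^{-6}$, which is false for large $m$.
\end{proof}

\section{Angles between geometric subgroups}\label{sec:angle}
In this section and the next, compact surfaces have nonempty boundary and no punctures.

\begin{theorem}\label{overlap}
For all $r$ and $\eps>0$ there is $h$ with the following property. Let $M=U\cup V$, where $U,V$ are connected subsurfaces whose frontiers in $M$ are disjoint unions of circles. Suppose that $U\cap V$ is connected of genus at least $h$, and that $M$ and $U\cap V$ have at most $r$ boundary components. Then $\|P_UP_V-P_M\|\le\eps$ in every unitary representation.
\end{theorem}

The point is that $h$ does not depend on the genus of $M$. We need a form of the Hodge index theorem.

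\begin{lemma}\label{hodge}
Let $\sum D_i$ be a simple normal crossing divisor on a smooth projective surface $X$. Let $E$ be a flat unitary bundle of Hilbert spaces on its complement $X^\circ$, without nonzero parallel sections. Let $\fii_i$ be a parallel section over the part of $X^\circ$ in a tubular neighbourhood of $D_i$. Then
\[\sum_iD_i^2\,\|\fii_i\|^2+2\sum_{i<j}\sum_{p\in D_i\cap D_j}\re\ip{\fii_i,\fii_j}_p\le0 .\]
\end{lemma}
\begin{proof}
Represent $D_i$ by a closed real $(1,1)$-form $\eta_i$ supported in its neighbourhood, and put $\eta=\sum\eta_i\fii_i$. The left side is $\int\ip{\eta\wedge\eta}$. Give $X^\circ$ a complete K\"ahler metric of Poincar\'e type, so that $\eta\in L^2$. By completeness, harmonic $L^2$ sections are parallel, hence zero. Thus there are compactly supported sections $u_n$ such that the trace of $\eta_n=\eta-dd^cu_n$ tends to zero in $L^2$. The wedge pairing is negative on trace-free $(1,1)$-forms. By Stokes' theorem,
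\[\int\ip{\eta\wedge\eta}=\int\ip{\eta_n\wedge\eta_n}\le C\|\operatorname{tr}\eta_n\|_{L^2}^2\to0.\qedhere\]
\end{proof}

Consider a nonseparating arc $a$ in $M$ which misses exactly $r$ boundary components. Let $U$ be a subsurface of genus at least $h$ which contains $a$ and the boundary components met by $a$, with $U\sm a$ connected. Let $\mu_r(h)$ be the supremum of $\|(P_{M\sm a}-P_M)P_U\|^2$ over all such data and all representations.

\begin{proposition}\label{ghost}
$\mu_r(h)\to0$ as $h\to\infty$.
\end{proposition}
\begin{proof}
Take data $(M_n,U_n,a,E_n)$ with $h\to\infty$, and unit vectors $\psi_n\in E_n^{M_n\sm a}$ orthogonal to the invariant vectors. Form the limit with respect to subsurfaces of the $U_n$ exhausting some $M_\infty\supset a$. It is enough to show that $P\psi=0$ for $\psi=\lim\psi_n$.

\smallskip
\emph{Step 1: $a$ joins different boundary components.}
Put $\lambda=\|P\psi\|^2$, and drop the index $n$. Boundary twists are central, and each of them lies in $G_U$ or fixes $\psi$. After projecting we may assume that they act trivially. We then also regard the boundary components as marked points $p_1,p_2,\dots$, with $a$ joining $p_1$ to $p_2$. The group is the product of $G_{M\sm a}$ and the normal subgroup of pushes of $p_1$. So we may assume that no nonzero vector is fixed by all pushes of $p_1$.

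Fix $m$. Extend $a\mapsto\psi$ to an equivariant map $\fii$ on arcs. For a band $A$ of genus $2m$, let $\fii(A)$ be the mean of $\fii$ over the arcs of Corollary \ref{square}. For large $n$, that corollary and Lemma \ref{indep} give
\begin{equation}\label{dsmall}
\|\fii(A)-\fii(A')\|\le3/m,\qquad|\ip{\fii(A),\psi}-\lambda|\le1/m,
\end{equation}
when $A$ is adjacent to $A'$, respectively to $a$. The constants below do not depend on $m$ or $n$.

\emph{A family of curves.}
Fix $w_0\ge r+20$ so large that Theorem \ref{T} holds in genus at least $w_0$ with at most $r+6$ boundary components. Write the genus of $M$ as $\sum\gamma_v$, where $v$ runs over the complete binary tree of some depth $L$ and $w_0\le\gamma_v\le3w_0$. Put
\[\tau_l=\lceil2^{l/2}+2^{(L-l)/2}\rceil,\qquad s_l=\tau_1+\dots+\tau_l .\]
To the vertex $v$ with binary address $(\epsilon_0,\dots,\epsilon_{l-1})$ attach the polynomials $\sum_{i<l}\epsilon_it^{2s_i}+jt^{2s_l}$, where $2\le j\le2\gamma_v$, or $0\le j\le2\gamma_v$ if $v$ is a leaf. Consider the hyperelliptic curves $y^2=\prod(x-b(t))$, the product being over all these polynomials $b$. Let $p_2$ be the Weierstrass section $D$ at infinity, and let $p_3,p_4,\dots$ be Weierstrass sections attached to the root.

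The family is a double cover of the Hirzebruch surface of degree $2s_L$, branched along the negative section and sections disjoint from it. Hence $|D^2|=s_L\le C2^{L/2}$. Each cluster of branch points at $t=0$ has odd size, and all exponents of $t$ are even. So the stable fibre has a component of genus $\gamma_v$ for each vertex, and a node $uu'=t^{\tau_l}$ for each edge ending at depth $l$.

Let $X$ be a smooth projective model which is unchanged near $D$ and is the minimal resolution of the stable model near $t=0$. We may assume that the marked sections and singular fibres form a simple normal crossing divisor. Taking a point of $X^\circ$ as the position of $p_1$, we get a flat bundle on $X^\circ$ without nonzero parallel sections. The vanishing circles at $t=0$ cut $M$ into \emph{blocks} $B_v$, and $a$ is a short arc in the root block.

\emph{An almost invariant vector.}
Embed three disjoint copies $\Theta_1,\Theta_2,\Theta_3$ of the binary tree in $M\sm a$. Root the first at $p_2$ and the other two at $p_1$. Let each cross each vanishing circle once. In each block choose one of finitely many patterns, with connected complement of genus at least $2$.

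Choose a depth $l_0$ such that the subsurfaces below its $K=2^{l_0}$ vertices have genus between $100m$ and $Cm$. Then $K\ge2^L/Cm$. Let $A_j$ be a band of genus $2m$ which follows $\Theta_1$ to the $j$-th subsurface, has its handles there, and returns along $\Theta_2$. These bands are adjacent to each other and to $a$. Put $\xi=\frac1K\sum\fii(A_j)$.

For an edge $e$ from $v$ to a child $v'$ at depth $l$, slide $p_1$ along $\Theta_3$ into $B_v\cup B_{v'}$. Let $H_e$ be the geometric subgroup of this union. We claim that for large $n$
\begin{equation}\label{delta}
\delta_e:=\operatorname{dist}(\xi,E^{H_e})\le Cm^{-1/2}(2^{-L/2}+2^{-l}).
\end{equation}
By (F1) and Theorem \ref{T}, it suffices to estimate $(t_c-1)\xi$ for circles $c\subset B_v\cup B_{v'}$ which meet the union of $\Theta_1$, $\Theta_2$ and the track of $p_1$ at most once.

The bands whose subsurfaces neither lie below $v$ nor contain $B_v$ enter $B_v\cup B_{v'}$ only along that track. Either $c$ misses them or it crosses them once. By Lemma \ref{mean} and \eqref{dsmall}, together they contribute at most $Cm^{-1}K^{-1/2}$. At most one subsurface contains $B_v$ or $B_{v'}$, and its band contributes at most $2/K$. There remain at most $C2^{-l}K$ bands, and each contributes at most $C/mK$, by Lemma \ref{mean} for a single band. This proves \eqref{delta}.

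\emph{The index inequality.}
Slide $p_1$ into $B_v$, and let $\fii_v$ be the image of $\xi$ under the product of the commuting projections $P_{B_u}$, over all $u$. It defines a parallel section near the component $v$ of the central fibre. For an edge $e=vv'$, the factors with $u\ne v,v'$ are the same for $\fii_v$ and $\fii_{v'}$. Hence $\|\fii_v-\fii_{v'}\|\le2\delta_e$. On the chain of rational curves over $e$, interpolate linearly between $\fii_v$ and $\fii_{v'}$.

Use a scalar multiple of these sections on the central fibre, $\psi$ on $D$, and zero elsewhere. The central fibre is reduced, so its contribution in Lemma \ref{hodge} is minus the sum of the squared differences at its nodes. Optimising the scalar gives
\[|\ip{\fii_{\rm root},\psi}|^2\le|D^2|\sum_e\frac{4\delta_e^2}{\tau_{l(e)}}
\le\frac{C2^{L/2}}m\sum_{l=1}^L\frac{2^l(2^{-L}+4^{-l})}{\tau_l}\le\frac Cm .\]
On the other hand $\psi$ is fixed by the groups of all blocks except the root. By \eqref{dsmall} and \eqref{delta}, $|\ip{\fii_{\rm root},\psi}-\lambda|\le Cm^{-1/2}$. As $m$ is arbitrary, $\lambda=0$.

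\smallskip
\emph{Step 2: the same statement holds for a nonseparating circle $\alpha$ in place of $a$.}
Assume that $E$ has no invariant vectors. Let $H$ be the space of equivariant maps $\fii$ from unoriented nonseparating circles to $E$. Let $\beta$ meet $\alpha$ once, and let $\gamma$ be nonseparating and disjoint from both. Define self-adjoint contractions $S,T$ of $H$ by
\[\ip{S\fii,\fii'}=\ip{\fii(\beta),\fii'(\alpha)},\qquad\ip{T\fii,\fii'}=\ip{\fii(\gamma),\fii'(\alpha)}.\]

Suppose that a unit vector $\fii$ has spectrum in $[\delta/2,\delta]$ for $1-S$, where $\delta>0$. Put $\zeta=\fii(\beta)-(S\fii)(\alpha)$ and $\chi=\fii(\gamma)-\fii(\alpha)$. Then $\|\zeta\|\le\sqrt{2\delta}$. Some circle meets both $\alpha$ and $\gamma$ once, so $\|(1-T)\fii\|\le\|\chi\|\le\sqrt{8\delta}$.

The vector $\zeta$ lies in $E^{M\sm(\alpha\cup\beta)}$. It is orthogonal to $E^{M\sm\alpha}$, because $(t_\alpha t_\beta)^3$ reverses $\alpha$ and preserves $\beta$. Also $\chi\in E^{M\sm(\alpha\cup\gamma)}$. By Step 1 in $M\sm\alpha$, we have $|\ip{\zeta,\chi}|\le\frac1{16}\|\zeta\|\|\chi\|\le\delta/4$ in large genus. But
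\[\re\ip{\zeta,\chi}=\re\ip{(1-S)\fii,T\fii}\ge\delta/2-\delta\sqrt{8\delta}.\]
Thus $\delta\ge1/128$. The graph of circles meeting once is connected, so $1-S$ has no kernel. Therefore $\|\fii\|\le C\|\fii(\alpha)-\fii(\beta)\|$ for all $\fii\in H$.

Now consider a limit vector $\psi$, and choose $u\in\M{M_\infty}$ with $u\alpha=\beta$. By Step 1 and Theorem \ref{T}, $P_{M_n\sm\alpha}u\psi_n$ has limit $P_{M_\infty\sm\alpha}u\psi$. This equals $P\psi$ by Corollary \ref{cut}(2). After averaging over the two orientations of $\alpha$, we get $\fii_n\in H$ with $\lim\fii_n(\alpha)=\lim\fii_n(\beta)=P\psi$. Hence $P\psi=0$.

\smallskip
\emph{Step 3: both ends of $a$ lie on one boundary component $\partial$.}
Let $\alpha$ be one of the other boundary circles of a neighbourhood of $a\cup\partial$. Up to isotopy, $M\sm a$ is obtained from $M\sm\alpha$ by cutting along an arc from $\partial$ to $\alpha$. Apply Step 1 to $(P_{M\sm a}-P_{M\sm\alpha})P_{U\sm\alpha}$ and Step 2 to $(P_{M\sm\alpha}-P_M)P_U$.
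\end{proof}

\begin{lemma}\label{exp}
$\mu_r(h)$ decays exponentially in $h$.
\end{lemma}
\begin{proof}
Let $\psi\in E^U$ be a unit vector. Put $\fii(a)=(P_{M\sm a}-P_M)\psi$ and $\Delta=\|\fii(a)\|^2$, and extend $\fii$ equivariantly. Then $\ip{\fii(a'),\psi}=\Delta$ for all $a'\in G_Ua$.

Fix $m$, and choose in $U$ a band $A$ of genus $2m$ with the same ends as $a$. Let $\sigma=\sum\fii(a_{ij})$, with $a_{ij}$ as in Corollary \ref{square}. In any limit with $h\to\infty$, the vector $\fii(a)/\|\fii(a)\|$ has no invariant part, by Proposition \ref{ghost} and Theorem \ref{T}. So $\|\sigma\|^2\le2m^2\Delta$ for large $h$. Also $\ip{\sigma,\psi}=m^2\Delta$, and $\sigma$ is in the range of $P_{M\sm A}-P_M$. Therefore
\[\|(P_{M\sm A}-P_M)\psi\|^2\ge m^2\Delta/2 .\]

We can pass from $M$ to $M\sm A$ by $4m+1$ cuts along nonseparating arcs in $U$, which alternately split one boundary component and merge two. Hence the left side is at most $(4m+1)\mu_r(h-4m-1)$. For $m=20$ we obtain $\mu_r(h)\le\frac12\mu_r(h-81)$ for all large $h$.
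\end{proof}

\begin{proof}[Proof of Theorem \ref{overlap}]
Removing discs from $M\sm V$ and pulling back the representation does not change the three projections. So we may assume that each component of $M\sm V$ meets $\partial M$. There is then a chain $V=V_0\subset\dots\subset V_l=M$ in which $V_j$ is $V_{j+1}$ cut along an arc. We can keep the number of boundary components bounded in terms of $r$. The genus of $U\cap V_{j+1}$ is then at least $h+j/2-C$. By Lemma \ref{exp}, for a unit vector $\psi\in E^U$,
\[\|(P_V-P_M)\psi\|^2=\sum_j\|(P_{V_j}-P_{V_{j+1}})\psi\|^2\le C\sum_{j\ge0}e^{-(h+j/2)/C}.\qedhere\]
\end{proof}

\section{Vanishing of cohomology}\label{sec:van}
We prove Theorem \ref{main} for $s=0$ and all $r\ge1$ by induction on $k$. The case $k=1$ is Theorem \ref{T}, since property (T) implies the vanishing of $H^1$ \cite{BHV}. Let $k\ge2$, and assume the result for $k-1$ and all $r\ge1$.

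\subsection{Restriction to a fixed subsurface}
\begin{lemma}\label{inj}
For every sufficiently large $w$ the following holds. If $g$ is large in terms of $r$ and $w$, and $W\subset M_{g,r}$ is a copy of $M_{w,1}$, then restriction $H^k(\M{M_{g,r}};E)\to H^k(G_W;E)$ is injective for all unitary $E$.
\end{lemma}
\begin{proof}
It suffices to prove injectivity for a cut along one nonseparating arc, when $g$ is large in terms of $r$. We can then merge all the boundary components, and afterwards lower the genus through surfaces with one or two boundary components.

Let $G=\M{M}$, and let $\mathcal O$ be the ordered complex of nonseparating systems of arcs between two given boundary points. It is $(g-2)$-connected, and $G$ is transitive on its $p$-simplices. The stabiliser of a $p$-simplex $\sigma$ is $\M{M\sm\sigma}$, of genus at least $g-p-1$ \cite{Wahl}. Let $C^p$, for $p\ge-1$, be the space of equivariant maps from $p$-simplices to $E$.

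We claim that $C^*$ is exact in any fixed range when $g$ is large. Write $P_\sigma$ for $P_{M\sm\sigma}$. Put $(Hc)(\sigma)=P_\sigma c(v,\sigma)$, where $(v,\sigma)$ is any simplex with first vertex $v$. If $\sigma_i$ are the faces of $\sigma$, then
\[(dHc+Hdc-c)(\sigma)=\sum_i(-1)^i(P_{\sigma_i}-P_\sigma)c(v,\sigma_i).\]
By Theorems \ref{overlap} and \ref{T}, these projections commute with limits as $g\to\infty$, on vectors fixed by the complement of a fixed compact subsurface. In the limit each summand vanishes, by Corollary \ref{cut}(2). Hence $\|dH+Hd-1\|<1$ for large $g$, uniformly in $E$. This proves the claim.

The spectral sequence of the augmented complex $\mathcal O$ has $E_1^{p,q}=H^q(G_{M\sm\sigma};E)$, for a $p$-simplex $\sigma$, and converges to zero in low degrees. By induction and (F3), for $q<k$ and $p\le k+1$ the $q$-th row is $H^q(G;\cc)\otimes C^*$. Thus no higher differential leaving $E_2^{-1,k}$ is nonzero, and so $E_2^{-1,k}=0$. This is the required injectivity.
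\end{proof}

\subsection{Local cocycles}
Fix $W=M_{w,1}$ so large that Lemmas \ref{inj} and \ref{prim} apply to it. Take its complex $\K$, with $\rho=1$, and let $I$ be the set of colours.

Let $Z_0\supset W$ have genus $h$ and boundary components $c_i$, $i\in I$. Glue to $c_i$ an increasing sequence of surfaces $\Omega_i(n)\cong M_{n,2}$. Put
\[Z(n)=Z_0\cup\bigcup_i\Omega_i(n),\qquad Z=Z(h).\]
For $J\subseteq I$ let $G_J$ be the geometric subgroup of $Z_0\cup\bigcup_{i\notin J}\Omega_i(h)$. Cutting along the circles $c_i$ shows that $G_J=\bigcap_{i\in J}G_i$.

We fix $h$, large in terms of $k$, $w$ and $\K$. In particular the inductive hypothesis, (F3) and Lemma \ref{inj} apply to these surfaces, and Theorem \ref{overlap} applies with $\eps$ small in terms of $|I|$.

Let $n\ge h$, and let $E_n$ be a representation of $\M{Z(n)}$. A homogeneous cochain on $G_Z$ is \emph{local} if, for each $i$, its values on tuples from $G_i$ lie in $E_n^{\Omega_i(n)}$.

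\begin{proposition}\label{local}
Suppose that the restrictions to $G_Z$ of classes $\eta_n\in H^k(\M{Z(n)};E_n)$ are represented by a bounded sequence of cocycles. Then they are represented by a bounded sequence of local cocycles.
\end{proposition}
\begin{proof}
The projections $P_i=P_{\Omega_i(n)}$ commute. Let $N_J$ be the range of $\prod_{i\in J}(1-P_i)$; it is a $G_J$-module. Let $Q$ be the quotient of $C^*(G_Z;E_n)$ by the local cochains. Restriction and projection give a resolution
\begin{equation}\label{cech}
0\to Q\to\bigoplus_{|J|=1}C^*(G_J;N_J)\to\bigoplus_{|J|=2}C^*(G_J;N_J)\to\cdots.
\end{equation}
Indeed, fix a tuple $(1,x_1,\dots,x_q)$ and a joint eigenspace of the $P_i$. The corresponding part of \eqref{cech} is zero or the augmented cochain complex of a simplex. Its vertices are the $i$ for which $P_i=0$ and all $x_l\in G_i$.

\smallskip
\emph{Step 1: the image of $\eta_n$ in $H^k(Q)$ is zero.}
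Let $\widetilde G_J$ be the subgroup of $\M{Z(n)}$ fixing each $c_i$, $i\in J$. Let $\widetilde Q$ be the total complex formed as in \eqref{cech} from the $C^*(\widetilde G_J;N_J)$. The image of $\eta_n$ comes from $H^k(\widetilde Q)$.

For $i\in J$, the group $L_i=G_{\Omega_i(n)}$ is normal in $\widetilde G_J$ and fixes no nonzero vector of $N_J$. By induction $H^q(\widetilde G_J;N_J)=0$ for $q<k$. Hence $H^k(\widetilde Q)$ injects into $\bigoplus_iH^k(\widetilde G_i;N_i)$.

Write $\widetilde G_i=L_iL_i'$, where $L_i'=G_{Z(n)\sm\Omega_i(n)}$. Let $N_i'$ be the subspace of $N_i$ fixed by $L_i'$. Lemma \ref{commute} gives $H^k(\widetilde G_i;N_i)=H^k(\widetilde G_i;N_i')$. The quotient $\widetilde G_i/L_i'=L_i/\ip{t_{c_i}}$ has no cohomology with coefficients in $N_i'$ in degrees less than $k$, by induction and the Gysin sequence. It acts trivially on $H^*(L_i';\cc)$. By the Hochschild--Serre spectral sequence, every class in $H^k(\widetilde G_i;N_i')$ is inflated from this quotient.

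Such a class is represented by a cocycle which vanishes on $L_i'\supseteq G_i$ and has values in $N_i'$. These values are killed by $1-P_j$ for all $j\ne i$. So it is by itself a cocycle of $\widetilde Q$, and its restriction to \eqref{cech} is zero. By the injectivity above, such cocycles span $H^k(\widetilde Q)$. This completes Step 1.

\smallskip
\emph{Step 2: the complex of invariant vectors.}
Put $R_J=(N_J)^{G_J}$. With the maps of \eqref{cech} these spaces form a finite complex $R$. Inside $E_n^{Z_0}$ consider the subspaces
\[A_i=E_n^{Z_0\cup\Omega_i(h)},\qquad B_i=E_n^{Z_0}\cap E_n^{\Omega_i(n)}.\]
Associate to any collection of them the union of the corresponding subsurfaces. In it, $\Omega_i(n)$ is kept as a separate component if $B_i$ is present and $A_i$ is not.

Adding one member to the collection either adds a disjoint component, whose projection commutes with the others, or performs one or two unions with overlap $Z_0$ or $\Omega_i(h)$. By Theorem \ref{overlap}, the intersection of the collection is the fixed space of the associated subsurface, and the hypothesis of Lemma \ref{distr} holds.

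Since $P_i$ commutes with $G_J$ for $i\in J$, we have
\[R_J=\Big(\bigcap_{j\notin J}A_j\Big)\Big/\sum_{i\in J}\Big(B_i\cap\bigcap_{j\notin J}A_j\Big),\]
and the maps of $R$ are induced by inclusions. Thus Lemma \ref{distr} gives an isomorphism
\begin{equation}\label{split}
R\cong\bigoplus_SH_S\otimes K_S,
\end{equation}
where the $K_S$ are finite dimensional complexes independent of $n$. This isomorphism and its inverse are bounded uniformly in $n$.

\smallskip
\emph{Step 3: boundedness.}
Let $\mathbf A=\prod_nE_n$ be the module of all sequences, $\mathbf B$ the submodule of bounded ones, and $\mathbf C=\mathbf A/\mathbf B$. Applying the projections termwise defines $Q$, $N_J$, $R$ and \eqref{cech} for these three modules. These constructions preserve the exact sequence $0\to\mathbf B\to\mathbf A\to\mathbf C\to0$.

By Step 1, our class in $H^k(Q(\mathbf B))$ dies in $H^k(Q(\mathbf A))$. We must show that it is zero. It suffices to prove that
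\begin{equation}\label{onto}
H^{k-1}(Q(\mathbf A))\to H^{k-1}(Q(\mathbf C))\quad\text{is onto.}
\end{equation}

Consider the $G_J$-modules $N_J\ominus R_J$. By induction and Lemma \ref{prim}, their versions for $\mathbf A$ and $\mathbf B$ have no cohomology in degrees less than $k$. In degree $k$ the cohomology for $\mathbf B$ injects into that for $\mathbf A$. So the version for $\mathbf C$ also has no cohomology in degrees less than $k$.

Together with (F3), this shows that the restriction maps
\[C^*(G_Z;\cc)\otimes R_J\to C^*(G_J;N_J)\]
are isomorphisms on cohomology in degrees less than $k$, for both $\mathbf A$ and $\mathbf C$. They commute with the maps of \eqref{cech}. Hence $H^{k-1}(Q)$ is naturally the part of degree $k-1$ of $H^*(G_Z;\cc)\otimes H^*(R)$. By \eqref{split}, $H^*(R(\mathbf A))\to H^*(R(\mathbf C))$ is onto. This proves \eqref{onto}.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
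Suppose that the inductive step fails for some $r\ge1$. Then there are surfaces $M_n\supset Z(n)$ with $r$ boundary components, representations $E_n$ without invariant vectors, and nonzero classes $\eta_n\in H^k(\M{M_n};E_n)$.

By Lemmas \ref{inj} and \ref{prim} we may scale $\eta_n|_{G_Z}$ to have norm $1$, for the quotient norm given by a finite resolution. Choose bounded local representatives by Proposition \ref{local}. Let $c$ be their limit, with values in the limit representation $E$. Its class is nonzero. By Lemma \ref{inj}, so is the class of $c|_{G_W}$.

Let $E'\subset E$ be the limit of the subspaces $(E_n)_W$. By Lemmas \ref{commute} and \ref{prim}, the class of $c|_{G_W}$ lies in $H^k(G_W;E')$. As the coboundaries are closed, there is a cycle $z\in C_k(\K)\otimes_{G_W}E'$ with $\ip{[c|_{G_W}],z}\ne0$.

Choose the outer arcs of colour $i$ in $(Z_0\sm W)\cup\Omega_i(h)$. Let each meet $\Omega_i(h)$ in one arc, and let these arcs together not separate $\Omega_i(h)$. This is possible because $h$ is large.

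Consider a term $\ip{\zeta,T_v\xi}$ in \eqref{term}, and let $i$ be the colour of $v$. The arguments of $c$ lie in $G_i$. So $\zeta$ is fixed by the group of $\Omega=\bigcup_n\Omega_i(n)$, and so is $\xi$. We work in the one-ended surface $M_\infty=Z\cup\Omega$. Apply Theorem \ref{overlap} to $M_n\sm W$ and a large compact part of $M_\infty$, and pass to the limit using Theorem \ref{T}. Since $E_n$ has no invariant vectors, this gives $P\xi=0$.

For each slot $s$ of colour $i$, choose $m$ outer arcs which run parallel to $e_s$ outside $\Omega$, so that all these arcs together do not separate $\Omega$. Any choice of one arc for each slot is the image of the original choice under an element of $G_\Omega$. It therefore gives the same value of $\ip{\zeta,T_v\xi}$. By Lemma \ref{average},
\[|\ip{\zeta,T_v\xi}|=|\ip{\zeta,\overline T_v\xi}|\le Cm^{-1/2}\]
for all $m$. Thus every term vanishes, contrary to the choice of $z$. The induction is complete.

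It remains to treat the other surfaces. If $r+s\ge1$, then $\M{M_{g,r}^s}$ is obtained from $\M{M_{g,r+s}}$ by dividing by $s$ central twists. The vanishing passes to each successive quotient by the Gysin sequence. Finally, pullback from $\M{M_g}$ to $\M{M_g^1}$ is injective on cohomology: multiplying a pulled back class by the Euler class and integrating over the fibre returns $2-2g$ times that class. \qed

\section{Finite index subgroups}\label{sec:app}
\begin{corollary}\label{finite}
Let $g\ge g_0(k,r,s)$, and let $\Gamma$ have finite index in $G=\M{M_{g,r}^s}$. For every unitary representation $E$ of $\Gamma$, the natural map
\[H^q(G;\cc)\otimes E^\Gamma\to H^q(\Gamma;E)\]
is an isomorphism for $q\le k$.
\end{corollary}
\begin{proof}
By Shapiro's lemma, $H^q(\Gamma;E)=H^q(G;\operatorname{Ind}_\Gamma^GE)$. The invariant vectors of the induced representation form a copy of $E^\Gamma$. Apply Theorem \ref{main} to their orthogonal complement.
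\end{proof}

Corollary \ref{mumford} follows from the case $E=\cc$ and the Madsen--Weiss theorem \cite{MW}. In degree two it has the following geometric meaning.

\begin{corollary}
For all sufficiently large $g$, every connected finite \'etale cover of the moduli stack of smooth curves of genus $g$ has rational Picard group of rank one, spanned by the Hodge class.
\end{corollary}
\begin{proof}
The first Betti number of the cover vanishes, so the first Chern class embeds its rational Picard group in its second rational cohomology \cite{Hain}. The latter is spanned by $\kappa_1$, a nonzero multiple of the Hodge class.
\end{proof}

\begin{thebibliography}{99}
\bibitem{And} J.~E. Andersen. Mapping class groups do not have Kazhdan's property (T). arXiv:0706.2184.
\bibitem{ACG} E.~Arbarello, M.~Cornalba and P.~Griffiths. \emph{Geometry of algebraic curves, II}. Springer, 2011.
\bibitem{BS} U.~Bader and R.~Sauer. Higher Kazhdan property and unitary cohomology of arithmetic groups. arXiv:2308.06517.
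\bibitem{BHV} B.~Bekka, P.~de la Harpe and A.~Valette. \emph{Kazhdan's property (T)}. Cambridge Univ. Press, 2008.
\bibitem{EH} M.~Ershov and S.~He. On finiteness properties of the Johnson filtrations. \emph{Duke Math. J.}, 167, 2018.
\bibitem{ENO} P.~Etingof, D.~Nikshych and V.~Ostrik. On fusion categories. \emph{Ann. of Math.}, 162, 2005.
\bibitem{FM} B.~Farb and D.~Margalit. \emph{A primer on mapping class groups}. Princeton Univ. Press, 2012.
\bibitem{Gal} S.~Galatius. Mod 2 homology of the stable spin mapping class group. \emph{Math. Ann.}, 334, 2006.
\bibitem{Gar} H.~Garland. $p$-adic curvature and the cohomology of discrete subgroups of $p$-adic groups. \emph{Ann. of Math.}, 97, 1973.
\bibitem{Gro} M.~Gromov. K\"ahler hyperbolicity and $L_2$-Hodge theory. \emph{J. Differential Geom.}, 33, 1991.
\bibitem{Hain} R.~Hain. Torelli groups and geometry of moduli spaces of curves. In \emph{Current topics in complex algebraic geometry}, MSRI Publ. 28, 1995.
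\bibitem{Har83} J.~Harer. The second homology group of the mapping class group of an orientable surface. \emph{Invent. Math.}, 72, 1983.
\bibitem{Har85} J.~Harer. Stability of the homology of the mapping class groups of orientable surfaces. \emph{Ann. of Math.}, 121, 1985.
\bibitem{Har86} J.~Harer. The virtual cohomological dimension of the mapping class group of an orientable surface. \emph{Invent. Math.}, 84, 1986.
\bibitem{Iv} N.~V. Ivanov. Fifteen problems about the mapping class groups. In \emph{Proc. Sympos. Pure Math.} 74, 2006.
\bibitem{KS} N.~Korevaar and R.~Schoen. Global existence theorems for harmonic maps to non-locally compact spaces. \emph{Comm. Anal. Geom.}, 5, 1997.
\bibitem{LP} C.~Labru\`ere and L.~Paris. Presentations for the punctured mapping class groups in terms of Artin groups. \emph{Algebr. Geom. Topol.}, 1, 2001.
\bibitem{LL} A.~Landesman and D.~Litt. Canonical representations of surface groups. \emph{Ann. of Math.}, 199, 2024.
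\bibitem{LSY} K.~Liu, X.~Sun and S.-T. Yau. Canonical metrics on the moduli space of Riemann surfaces, I. \emph{J. Differential Geom.}, 68, 2004.
\bibitem{MW} I.~Madsen and M.~Weiss. The stable moduli space of Riemann surfaces: Mumford's conjecture. \emph{Ann. of Math.}, 165, 2007.
\bibitem{Mok} N.~Mok. Harmonic forms with values in locally constant Hilbert bundles. \emph{J. Fourier Anal. Appl.}, special issue, 1995.
\bibitem{Mor} S.~Morita. Characteristic classes of surface bundles and bounded cohomology. In \emph{A f\^ete of topology}, Academic Press, 1988.
\bibitem{Nori} M.~V. Nori. Zariski's conjecture and related problems. \emph{Ann. Sci. \'Ecole Norm. Sup.}, 16, 1983.
\bibitem{Now} P.~W. Nowak. Property (T) and nonlinearity of mapping class group quotients. arXiv:2609.12196.
\bibitem{Par} L.~Paris. Actions and irreducible representations of the mapping class group. \emph{Math. Ann.}, 322, 2002.
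\bibitem{PR} L.~Paris and D.~Rolfsen. Geometric subgroups of mapping class groups. \emph{J. Reine Angew. Math.}, 521, 2000.
\bibitem{Pen} R.~C. Penner. Decorated Teichm\"uller theory of bordered surfaces. \emph{Comm. Anal. Geom.}, 12, 2004.
\bibitem{Put1} A.~Putman. The second rational homology group of the moduli space of curves with level structures. \emph{Adv. Math.}, 229, 2012.
\bibitem{Put2} A.~Putman. The stable cohomology of the moduli space of curves with level structures. arXiv:2209.06183.
\bibitem{Sh} Y.~Shalom. Rigidity of commensurators and irreducible lattices. \emph{Invent. Math.}, 141, 2000.
\bibitem{St} M.~Stukow. Commensurability of geometric subgroups of mapping class groups. arXiv:0707.3430.
\bibitem{Wahl} N.~Wahl. Homological stability for mapping class groups of surfaces. In \emph{Handbook of moduli, III}, International Press, 2013.
\end{thebibliography}
\end{document}
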